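\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Part}[1]{\medskip\noindent\textbf{#1}}

\title{Lyapunov exponents for arbitrary matrices with Ginibre noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a fixed, arbitrarily small amount of complex Ginibre noise makes the Lyapunov spectrum of a large random matrix product locally equally spaced. If $A_1,A_2,\ldots$ are iid $n\times n$ matrices of norm at most one and $G_1,G_2,\ldots$ are normalized Ginibre matrices, then as $n\to\infty$ the Lyapunov exponents of the sequence $A_t+\sigma G_t$ have `picket fence' statistics around all but $o(n)$ indices. The law of $A_t$ is otherwise unrestricted, and may be a point mass. The proof combines a Mermin--Wagner argument for the stationary measure on flags with a dimension-free bound on how much a long product remembers its initial flag.

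\medskip\noindent
\emph{AMS 2020 Mathematics Subject Classification: 60B20, 37H15}

\medskip\noindent
\emph{Keywords: Lyapunov exponents, picket fence statistics, universality, Furstenberg measure}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model and main result}
Let $X_1,X_2,\ldots$ be iid random $n\times n$ matrices, and write $y_1(T)\ge\cdots\ge y_n(T)$ for the squared singular values of $X_T\cdots X_1$. Once $\E\log^+\|X_1\|$ is finite, the theorems of Furstenberg--Kesten \cite{FK} and Oseledets \cite{Os} provide deterministic limits
\[
\lambda_k=\lim_{T\to\infty}\frac{\log y_k(T)}{T}.
\]
We call these the Lyapunov exponents, keeping the normalization of \cite{AVP}, which is twice the customary one. For large $n$ their overall distribution depends on the ensemble \cite{Ne}, although matrices with iid centered entries share a common limit under regularity assumptions \cite{IN,HJ}.

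The finer question is whether the \emph{spacings} are universal. The exponents of Ginibre matrices are known exactly \cite{Ne,Fo}, and locally they form an arithmetic progression. This `picket fence' is the long-time end of a family of local statistics for Ginibre products \cite{ABK,LWW}. Ahn and Van Peski \cite{AVP} found it at the top of the spectrum for all mixtures of Ginibre and truncated unitary matrices, and proposed that it occurs far more widely. Ahn \cite{Ah} proved a related universality theorem for the largest singular values of products of right unitarily invariant matrices. All of these results on spacings rest on invariance, which makes the stationary measure on flags uniform. Without it, each exponent is an integral against an unknown measure, and the question is to compare these integrals with error $o(1/n)$.

Our main result shows that a small Gaussian component is enough, whatever the rest of the matrix may be.

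\begin{definition}
Let $G$ be an $n\times n$ matrix of iid centered complex Gaussians of variance $1/n$. For $\sigma>0$, a random matrix is \emph{$\sigma$-noisy} if it has the form $X=A+\sigma G$, where $A$ is independent of $G$ and $\|A\|\le1$ almost surely.
\end{definition}

\begin{theorem}\label{thm:intro}
Fix $\sigma>0$. For each $n$, take an iid sequence of $\sigma$-noisy $n\times n$ matrices, with Lyapunov exponents $\lambda_1(n)\ge\cdots\ge\lambda_n(n)$. There are sets $\mathcal K_n\subset\{1,\ldots,n-1\}$ of size $n-o(n)$ such that, for each $j\in\Z$,
\[
\frac{\lambda_{k+j}(n)-\lambda_k(n)}{\lambda_k(n)-\lambda_{k+1}(n)}\longrightarrow -j\qquad\text{as }n\to\infty,\text{ uniformly in }k\in\mathcal K_n .
\]
\end{theorem}

The matrix $A$ may be deterministic, singular, non-normal or banded, and its entries may be dependent in any way. The laws for different $n$ need not be related, and no limiting spectrum is assumed. By scaling, any fixed bound on $\|A\|$ will do. To our knowledge the theorem is new even for a deterministic diagonal $A$. Neither the noise nor the exceptional indices can be dispensed with; see Examples \ref{ex:diag} and \ref{ex:edge}.

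\subsection{Connection with Dyson Brownian motion}
Adding Gaussian noise to a Hermitian matrix produces sine kernel statistics from very general initial data \cite{Jo,LSY}. Theorem \ref{thm:intro} is a counterpart for Lyapunov exponents. Earlier work on general noisy products gives lower bounds on the gaps, in fixed dimension \cite{AFGQ,BDQ} and, in work of Drogin \cite{Dr}, of the correct order $1/n$. The case of orthogonal $A$, which is again invariant, is treated in \cite{BQ}.

There is no closed equation here for the exponents, as there is for Dyson's eigenvalues, so we work with the flag that the product transports. Its stationary law can be very far from uniform. We show that it is nevertheless almost invariant under rotations of any bounded number of consecutive flag vectors. The starting point is the relation between gaps and entropy, which goes back to Furstenberg \cite{Fu}; see \cite{Le} for the fibrewise version and \cite{BBP,Dr} for versions involving Fisher information. A rotation of two neighboring vectors is a commutator of rotations involving a third vector at any distance $r$. Each dyadic range of $r$ charges a fixed price for breaking the symmetry, and the total price is bounded. This is modeled on the Mermin--Wagner argument \cite{MW} against continuous symmetry breaking in two dimensions.

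Approximate invariance is not sufficient by itself, because events of probability $1/n$ can change a gap by its own size. To control them we show that, at most indices, changing the initial flag changes the accumulated logarithmic growth by only $O(1)$, uniformly in time and dimension. This estimate comes from a second logarithmic divergence, which shows that increasing the noise strictly increases $\lambda_1+\cdots+\lambda_k$. Together, the two facts reduce the theorem to a calculation with a unitarily invariant matrix of bounded size.

\subsection{How universal?}
Our theorem concerns the bulk of the spectrum and requires a complex Gaussian component. It therefore does not settle the prediction of \cite{AVP} about the top exponents of matrices with general iid entries. It shows instead that, in the presence of noise, the picket fence requires no invariance and no independence between entries. We have not identified the local spacing with the slope of the macroscopic profile $k/n\mapsto\lambda_k$, and we do not treat real noise. Our argument permits $\sigma$ to decay sufficiently slowly with $n$, but we do not determine the optimal rate.

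\section{Main Results}

Throughout, $X_t=A_t+\sigma G_t$ are iid $\sigma$-noisy matrices, and
\[
X_{t,s}=X_t\cdots X_{s+1},\qquad g_k=\lambda_k-\lambda_{k+1},\qquad \Lambda_k=\lambda_1+\cdots+\lambda_k .
\]
All constants and limits are uniform in the law of $A_1$.

\begin{theorem}\label{thm:main}
Fix $\sigma>0$.
\begin{enumerate}[(i)]
\item There is $c>0$ such that $g_k\ge c/n$ for all $k<n$. For every $\e>0$ there is $C$ such that, for large $n$, we have $g_k\le C/n$ for all but $\e n$ indices.
\item As $n\to\infty$,
\[
\frac1n\sum_{k=1}^{n-2}\min\big(1,\,n|g_{k+1}-g_k|\big)\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

Theorem \ref{thm:intro} follows. Indeed, by (ii) we can choose $r_n\to\infty$ slowly so that, for all but $o(n)$ indices $k$, we have $n|g_{k+j}-g_k|\le1/r_n$ for $|j|\le r_n$. Now divide by $ng_k\ge c$. The lower bound in (i) is a version of an estimate in \cite{Dr}, and we include a short proof.

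\begin{definition}
For $X\in\GL_n(\C)$ and $Q\in U(n)$, write $XQ=Q'R$ with $Q'$ unitary and $R$ upper triangular with positive diagonal. Set
\[
X\cdot Q=Q',\qquad \gamma_k(X,Q)=\log R_{kk}^2 .
\]
This defines an action of $\GL_n(\C)$, and $\gamma_k(X'X,Q)=\gamma_k(X',X\cdot Q)+\gamma_k(X,Q)$.
\end{definition}

For $X=A+\sigma G$, given $A$ and $Q$, the pair $(Q',R)$ has density proportional to
\begin{equation}\label{eq:QR}
\exp\Big(-\frac n{\sigma^2}\|R-Q'^*AQ\|_{\HS}^2\Big)\prod_{i=1}^nR_{ii}^{2(n-i)+1}
\end{equation}
with respect to Haar and Lebesgue measure. Hence the chain $Q_t=X_t\cdot Q_{t-1}$ has a unique stationary measure $\nu$, with a smooth positive density. By uniqueness, $\nu$ is invariant under right multiplication by diagonal unitary matrices. It is the Furstenberg measure on flags, lifted to $U(n)$.

\begin{definition}
For an interval $W\subset\{1,\ldots,n\}$, let $U(W)\subset U(n)$ be the unitary group of the coordinates in $W$. Let $\nu^W$ be the law of $QU$, where $Q\sim\nu$ and $U$ is an independent Haar element of $U(W)$. We write $\|\cdot\|_1$ for the $L^1$ distance between densities.
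\end{definition}

\begin{theorem}\label{thm:haar}
Fix $\sigma>0$ and $d\ge2$. As $n\to\infty$,
\[
\frac1n\sum_{a=0}^{n-d}\big\|\nu-\nu^{\{a+1,\ldots,a+d\}}\big\|_1\longrightarrow0 .
\]
\end{theorem}

\begin{theorem}\label{thm:forget}
Fix $\sigma,\e>0$. There are $K,\alpha>0$ such that, for large $n$, all but $\e n$ indices $a$ have the following property. For every $k$ with $|k-a|\le\alpha n$, every $T\ge1$ and all $Q,Q'\in U(n)$,
\begin{equation}\label{eq:forget}
\E\big|\gamma_k(X_{T,0},Q)-\gamma_k(X_{T,0},Q')\big|\le K .
\end{equation}
\end{theorem}

\begin{example}\label{ex:diag}
If $A$ is deterministic and diagonal and $\sigma=0$, the exponents are the numbers $\log|A_{kk}|^2$, so any pattern of gaps can occur. Theorem \ref{thm:intro} says that any fixed $\sigma>0$ erases the pattern at almost every index.
\end{example}

\begin{example}\label{ex:edge}
For $A=0$ one has $g_k=1/(n-k)$ \cite{Fo}, so the picket fence fails at the bottom of the spectrum. It can also fail at the top. Let $A$ be a rank one orthogonal projection and $\sigma=1/4$. Then $\lambda_1\ge0$ by \eqref{eq:sub} below, while $\Lambda_2\le\E\log\|\wedge^2X_1\|^2\le2\log(3/4)+o(1)$. Thus $g_1\ge1/2$ for large $n$. On the other hand $\lambda_1-\lambda_j$ is bounded uniformly in $j\le n/2$, by Lemma \ref{lem:basic}(c).
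\end{example}

\section{Proofs}

Constants $C,c>0$ may depend on $\sigma$, on the parameters $\e,\delta$ of the statement being proved, and on any subscripts. We take $n$ large in terms of all fixed parameters. The letter $G$ also denotes rectangular Gaussian matrices, always with entries of variance $1/n$. We write $s_1\ge s_2\ge\cdots$ for singular values and $Q^{[k]}$ for the first $k$ columns of $Q$. An \emph{isometry} is a matrix with orthonormal columns.

If $F$ is a vector-valued homogeneous polynomial map and $\Xi$ is a centered, circularly symmetric Gaussian, then
\begin{equation}\label{eq:sub}
\E\log\|F(B+\Xi)\|\ge\max\big(\log\|F(B)\|,\ \E\log\|F(\Xi)\|\big).
\end{equation}
This holds because $\E\log\|F(B+z\Xi)\|$ and $\E\log\|F(zB+\Xi)\|$ are radial subharmonic functions of $z\in\C$.

\subsection{Preliminary estimates}
The use of noise to glue products in (c) below is as in \cite{FGQ}.

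\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item Let $B$ be $n\times k$ with $k\le n$ and $\|B\|\le1$, and let $x\ge C$. Then $\P(\|B+\sigma G\|>x)\le x^{-cn}$. If $k\le(1-\e)n$, then also $\P(s_k(B+\sigma G)<1/x)\le x^{-cn}$. In particular, for such $k$ and fixed $A_1,Q$, we have $\P(|\gamma_k(X_1,Q)|>x)\le e^{-cnx}$.
\item For fixed $A_1,A_2$, any $n\times n$ matrix $M$, and $n\times k$ isometries $U,V$,
\[
\E\log|\det V^*X_1U|^2\ge-Cn,\qquad \E\log|\det V^*X_2MX_1U|^2\ge\log\|\wedge^kM\|^2-Cn .
\]
\item We have $T\Lambda_k\le\E\log\|\wedge^kX_{T,0}\|^2\le T\Lambda_k+Cn$. Moreover $\lambda_k=\E\gamma_k(X_1,Q)$ for an independent $Q\sim\nu$, and $|\lambda_k|\le C$ for $k\le(1-\e)n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The norm bound is standard. If the norm is at most $x^{\e/2}$ and $s_k<1/x$, then $\|(B+\sigma G)v\|\le2/x$ for some $v$ in a net of the unit sphere of mesh $x^{-1-\e/2}$. The net has at most $(3x^{1+\e/2})^{2k}$ points, and each contributes probability at most $(C/x)^{2n}$. For the last claim, $R_{kk}$ lies between $s_k(X_1Q^{[k]})$ and $\|X_1\|$.

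(b) By \eqref{eq:sub} we may take $A_1=A_2=0$. The first bound follows from $\E\log|\det G|^2\ge-Cn$ for $k\times k$ matrices $G$. For the second, take $M$ diagonal with decreasing nonnegative entries, and multiply its last $n-k$ entries by $z$. The expectation is radial and subharmonic in $z$, so it is at least its value at $z=0$.

(c) Put $a_T=\E\log\|\wedge^kX_{T,0}\|^2$. This is subadditive, so $a_T\ge T\Lambda_k$. We have $\|\wedge^k(M'XM)\|\ge\|\wedge^kM'\|\,\|\wedge^kM\|\,|\det V^*XU|$, where $U$ and $V$ consist of top singular vectors of $M$ and $M'$. Thus (b) gives $a_{T+T'+1}\ge a_T+a_{T'}-Cn$. So $a_{T-1}-Cn$ is superadditive, which gives the upper bound. By (b), $\E\sum_{i\le k}\gamma_i(X_{T,0},Q)$ lies between $a_{T-2}-Cn$ and $a_T$ for every $Q$. Take $Q\sim\nu$, divide by $T$ and let $T\to\infty$. The bound on $\lambda_k$ follows from (a).
\end{proof}

The next lemma describes a uniformly distributed initial flag. It uses the Gelfand--Naimark formula \cite{GN}: if $Y\in\GL_d(\C)$ has squared singular values $y_1,\ldots,y_d$ and $U$ is Haar in $U(d)$, then
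\begin{equation}\label{eq:GN}
\E\exp\Big(\sum_{b=1}^d t_b\gamma_b(Y,U)\Big)=\frac{\det(y_a^{z_b})_{a,b}}{\det(y_a^{d-b})_{a,b}}\prod_{b<b'}\frac{b'-b}{z_b-z_{b'}},\qquad z_b=t_b+d-b .
\end{equation}

\begin{lemma}\label{lem:iso}
Let $\ell_j(Y)=\E\gamma_j(Y,U)$.
\begin{enumerate}[(a)]
\item For $i<j$ we have $\E e^{\gamma_j(Y,U)-\gamma_i(Y,U)}\le1$, and hence $\ell_i\ge\ell_j$.
\item Let $d=6m$, and put
\[
S(Y)=\ell_m-\ell_{5m},\qquad V(Y)=\sum_{j=2m}^{4m-1}|\ell_j-2\ell_{j+1}+\ell_{j+2}| .
\]
Then $V\le\min(2S,\,Ce^{CS}m^{-1/2})$, with an absolute constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of \eqref{eq:GN} is symmetric in $z$. It therefore equals $1$ at $t=(j-i)(e_j-e_i)$, and Jensen's inequality gives (a). This also gives $V\le2S$, so in (b) we may assume $m$ is large. By continuity we may assume the $y_a$ are distinct.

Differentiate \eqref{eq:GN} at $t=0$. By Cramer's rule, $\ell_j+\sum_{b\ne j}(b-j)^{-1}$ is the coefficient of $y^{d-j}$ in the polynomial of degree less than $d$ that interpolates $y^{d-j}\log y$ at the $y_a$. Write $\log y=\int_0^\infty(\frac1{1+x}-\frac1{y+x})\,dx$ and $\chi(y)=\prod_a(y-y_a)$. The interpolant of $y^{d-j}/(y+x)$ is
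\[
\frac{y^{d-j}-(-x)^{d-j}\chi(y)/\chi(-x)}{y+x}.
\]
Its coefficient of $y^{d-j}$ is $x^{-1}\P(N_\mu<j)$, where $x=e^\mu$ and $N_\mu$ is a sum of independent Bernoulli variables with means $y_a/(y_a+e^\mu)$. Subtracting consecutive values of $j$ gives
\begin{equation}\label{eq:bern}
\ell_j-\ell_{j+1}=\int_{-\infty}^\infty\P(N_\mu=j)\,d\mu-\frac1j-\frac1{d-j}.
\end{equation}

Let $v(\mu)=\Var N_\mu$. Direct differentiation gives $\frac d{d\mu}\E N_\mu=-v$ and $|v'|\le v$. Let $I$ be the interval on which $3m/2\le\E N_\mu\le9m/2$. For $\mu\in I$, Chebyshev's inequality gives $\P(m\le N_\mu<5m)\ge1/2$. Summing \eqref{eq:bern} therefore yields $|I|\le2S+16$. Since $\int_Iv=3m$, we get $v\ge3m|I|^{-1}e^{-|I|}$ throughout $I$.

The law of $N_\mu$ is unimodal and $|\E e^{\mathrm i\theta N_\mu}|\le e^{-v(1-\cos\theta)}$. Hence
\[
\sum_j|\P(N_\mu=j+1)-\P(N_\mu=j)|\le2\max_j\P(N_\mu=j)\le Cv^{-1/2},
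\]
and $I$ contributes at most $Ce^{CS}m^{-1/2}$ to $V$. Outside $I$ we have $\P(2m\le N_\mu\le4m)\le4v/m^2$, and $\int v=6m$. So the complement of $I$ contributes $O(1/m)$, as do the last two terms of \eqref{eq:bern}.
\end{proof}

We will apply this to diagonal blocks. Let $W=\{a+1,\ldots,a+d\}$ and $XQ=Q'R$, and let $Y$ be the $W\times W$ block of $R$. Identifying $U(W)$ with $U(d)$, we have for $U\in U(W)$
\begin{equation}\label{eq:window}
X\cdot(QU)=Q'\,(Y\cdot U),\qquad \gamma_{a+j}(X,QU)=\gamma_j(Y,U).
\end{equation}

\subsection{Local invariance of the stationary measure}
For a positive density $f$ on $U(n)$, set
\[
f_W(Q)=\int_{U(W)}f(QU)\,dU,\qquad h_W[f]=f/f_W,\qquad \mathcal H_W(f)=\int f\log h_W[f] .
\]
The functional $\mathcal H_W$ is convex. Let $X_*f$ be the pushforward of $f$ under $Q\mapsto X\cdot Q$. This map permutes the cosets $QU(W)$, acting on each as in \eqref{eq:window}. The Jacobian of $U\mapsto Y\cdot U$ is $\exp(-\sum_{i<j}(\gamma_i-\gamma_j)(Y,U))$. Consequently
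\begin{equation}\label{eq:jac}
h_W[X_*f](X\cdot Q)=h_W[f](Q)\,\exp\Big(\sum_{i<j\text{ in }W}(\gamma_i-\gamma_j)(X,Q)\Big).
\end{equation}
We identify $\nu$ with its density.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The upper bound follows from Lemma \ref{lem:basic}(c) and Markov's inequality. For the lower bound let $W=\{k,k+1\}$, $X=X_1$ and $Q\sim\nu$, and put
\[
\zeta=\log h_W[\nu](X\cdot Q)-\log h_W[\nu](Q)-(\gamma_k-\gamma_{k+1})(X,Q).
\]
By \eqref{eq:jac}, $\E e^\zeta=1$, and by stationarity $\E\zeta=-g_k$. So $g_k=\E(e^\zeta-1-\zeta)\ge c\,\E\tanh^2\zeta$.

Condition on $A_1$, $Q$, $X\cdot Q$ and all entries of $R$ except $R_{kk}$. Then $\zeta$ is a constant minus $w=\log R_{kk}^2$. By \eqref{eq:QR}, the log-density of $w$ is $(n-k+1)w-n\sigma^{-2}(e^{w/2}-b)^2$ up to a constant, where $|b|\le1$. Since $\E R_{kk}^2\le1+\sigma^2$, its Fisher information has expectation at most $Cn$. Integration by parts gives
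\[
1-\E\tanh^2\zeta=\E\tanh'\zeta\le(Cn\,\E\tanh^2\zeta)^{1/2},
\]
and hence $\E\tanh^2\zeta\ge c/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:haar}]
Every element of $U(\{a+1,\ldots,a+d\})$ is a product of at most $d^2$ elements of its subgroups $U(\{k,k+1\})$. It therefore suffices to treat $d=2$. We may also restrict to $k\le(1-2\e)n$, for an arbitrary fixed $\e>0$.

Let $D_{ij}$ be the complex left-invariant vector field on $U(n)$ associated with the matrix unit $E_{ij}$, and put $|\nabla\varphi|^2=\sum_{i,j}|D_{ij}\varphi|^2$. This is the squared gradient for the bi-invariant Hilbert--Schmidt metric.

\Part{Part 1: Gaps bound Fisher information.}
Let $X(s)=A+B(s)$ for $0\le s\le\sigma^2$, where $B$ is a complex matrix Brownian motion with entries of variance $s/n$. Put $X=X(\sigma^2)$, and let $f^s$ be the conditional expectation of $X_*\nu$ given the path up to time $s$. Then $\E f^s=\nu$. By convexity, \eqref{eq:jac} and Lemma \ref{lem:basic}(c),
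\begin{equation}\label{eq:entropy}
\mathcal H_W(\nu)\le\E\mathcal H_W(f^0)\le\E\mathcal H_W(f^s)\le\E\mathcal H_W(X_*\nu)=\mathcal H_W(\nu)+\sum_{i<j\text{ in }W}(\lambda_i-\lambda_j).
\end{equation}
For $s<\sigma^2$ we have $f^s(Q)=F_s(X(s),Q)$, where $F_s(Z,\cdot)$ is the density of $(Z+\sqrt{\sigma^2-s}\,G)\cdot Q_0$ with $Q_0\sim\nu$. By \eqref{eq:QR}, $F_s$ is smooth and positive.

Write $h_W^s=h_W[f^s]$. Both $f^s(Q)$ and $f^s_W(Q)$ are martingales. By It\^o's formula, the drift of $f^s\log h^s_W$ is thus $\frac1{4n}|\nabla_Z\log h_W^s|^2f^s$, where $\nabla_Z$ is the gradient in the matrix argument. We may stop when $\|X(s)\|$ reaches a large level, since \eqref{eq:entropy} also holds at stopping times. Letting the level tend to infinity gives
\[
\E\int_0^{\sigma^2/2}\!\!\int|\nabla_Z\log h^s_W|^2f^s\,dQ\,ds\le4n\sum_{i<j\text{ in }W}(\lambda_i-\lambda_j).
\]
Invariance of $G$ gives $F_s(UZ,UQ)=F_s(Z,Q)$ for all $U\in U(n)$. Differentiating in $U$ shows that $|\nabla\log h^s_W|\le\|X(s)\|\,|\nabla_Z\log h^s_W|$.

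From now on we drop $s$ from the notation. Let $\langle\,\cdot\,\rangle$ denote expectation on the event $\|X(s)\|\le1+3\sigma$, averaged over $s\in[0,\sigma^2/2]$. This event has probability $1-o(1)$. We have proved
\[
\mathcal I_W:=\Big\langle\int|\nabla\log h_W|^2f\Big\rangle\le Cn|W|^2(\lambda_{\min W}-\lambda_{\max W}).
\]
Consider a family of intervals of length $r$ in $[1,(1-\e)n]$ that covers each point at most twice. By Lemma \ref{lem:basic}(c),
\begin{equation}\label{eq:sumrule}
\sum_W\mathcal I_W\le Cnr^2 .
\end{equation}
Put $J_{ij}=\langle\int|D_{ij}\log f|^2f\rangle$. If $i,j\in W$ then $D_{ij}f_W=0$, so $\sum_{i,j\in W}J_{ij}\le\mathcal I_W$. Applying \eqref{eq:sumrule} to half-overlapping intervals, we obtain for $r\le2\sqrt n$
\begin{equation}\label{eq:J}
\sum_{i\le(1-2\e)n+1}\ \sum_{i<j\le i+r}J_{ij}\le Cnr^2 .
\end{equation}

\Part{Part 2: A commutator inequality.}
Fix $W=\{k,k+1\}$ and put $\psi=\sqrt{h_W}$. In this part $\|\varphi\|^2=\langle\int|\varphi|^2f_W\rangle$, so that $\|\nabla\psi\|^2=\mathcal I_W/4$. On each coset $QU(W)$, the function $\psi$ is invariant under diagonal matrices. It is therefore a function on a two-sphere, of $L^2$ norm one. Expand it in spherical harmonics as $\psi=\sum_{l\ge0}\psi_l$. The functions $D_{k,k+1}\psi_l$ are orthogonal, with squared norms $l(l+1)\|\psi_l\|^2$. Thus for each $N$
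\begin{equation}\label{eq:high}
\sum_{l>N}\|\psi_l\|^2\le\mathcal I_W/N^2,
\end{equation}
and
\[
\sum_{l=1}^N\|\psi_l\|^2=\Big\langle\int\overline\varphi\,(D_{k,k+1}\psi)\,f_W\Big\rangle,\qquad\text{where}\quad\varphi=\sum_{l=1}^N\frac{D_{k,k+1}\psi_l}{l(l+1)} .
\]
The function $\varphi$ has the form $\int_{SU(2)}\kappa_N(U)\psi(\,\cdot\,U)\,dU$ for a smooth kernel depending only on $N$. In particular $|\varphi|\le C_N$.

For $j\notin W$ put $|\nabla_j\varphi|^2=\sum_{i\in W}(|D_{ij}\varphi|^2+|D_{ji}\varphi|^2)$ and $e_{kj}=\|\nabla_j\psi\|^2$. The expression $|\nabla_j\,\cdot\,|$ commutes with right translation by $U(W)$. Hence
\[
\|\nabla_j\varphi\|^2\le C_Ne_{kj},\qquad\|\nabla_j\log f_W\|^2\le2(J_{kj}+J_{k+1,j}),
\]
the latter by convexity of Fisher information. Now substitute $D_{k,k+1}=[D_{kj},D_{j,k+1}]$ and integrate the outer derivative by parts in each of the two terms. It falls on $\overline\varphi$ or on $f_W$, and we obtain
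\begin{equation}\label{eq:bog}
\sum_{l=1}^N\|\psi_l\|^2\le C_N\Big(e_{kj}+\sqrt{e_{kj}(J_{kj}+J_{k+1,j})}\Big)\qquad\text{for every }j\notin W .
\end{equation}

\Part{Part 3: Choosing the scale.}
Sums over $k$ run over $k\le(1-2\e)n$. By \eqref{eq:sumrule} with $r=2$, we have $\sum_k\sum_je_{kj}\le Cn$. There is therefore a dyadic $r\in[2,\sqrt n]$ with
\[
\sum_k\sum_{r<j-k\le2r}e_{kj}\le\frac{Cn}{\log n}.
\]
Average \eqref{eq:bog} over these pairs $(k,j)$, and use Cauchy--Schwarz and \eqref{eq:J}. Adding \eqref{eq:high} gives
\[
\frac1n\sum_k\|\psi-\psi_0\|^2\le\frac{C_N}{\sqrt{\log n}}+\frac C{N^2},
\]
where $\psi$ depends on $k$. The left side thus tends to zero. On each sphere, $\int|\psi^2-1|\le2\sqrt2\,(\int|\psi-\psi_0|^2)^{1/2}$. Since $\nu=\E f^s$ for every $s$,
\[
\|\nu-\nu^W\|_1\le\Big\langle\int|\psi^2-1|f_W\Big\rangle+o(1)\le2\sqrt2\,\|\psi-\psi_0\|+o(1).
\]
Averaging over $k$ completes the proof.
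\end{proof}

\subsection{Forgetting the initial flag}
Let $\lambda'_k$ and $\Lambda'_k$ refer to the matrices $X_t'=A_t+\frac\sigma2G'_t$, which carry less noise. Lemma \ref{lem:basic} applies to them as well.

\begin{lemma}\label{lem:increase}
For every $\e>0$ there is $\delta>0$ such that $\Lambda_k-\Lambda'_k\ge\delta n$ for all but $4\e n$ indices $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(c) and the Hardy--Littlewood maximal inequality, there is $\kappa=\kappa(\sigma,\e)$ such that all but $\e n$ of the indices $k\in[\e n,(1-\e)n]$ satisfy
\begin{equation}\label{eq:regular}
\lambda'_{k-i}-\lambda'_{k+i}\le\kappa i/n\qquad(1\le i\le\e n/2).
\end{equation}
Fix such a $k$. Let $r=\lfloor\beta n\rfloor$ and $p=k-r$. We will choose a large integer $L$, and then a small $\beta>0$.

\Part{Part 1: Adding noise to some of the vectors.}
Write $X_t=X'_t+\theta G''_t$, where $\theta=\sqrt3\sigma/2$. Let $Q'_t=X'_t\cdot Q'_{t-1}$ be stationary, and let $\Pi_t$ project onto the orthogonal complement of the first $p$ columns of $Q'_t$. Define
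\[
\widehat X_t=X'_t+\theta G''_t\Pi_{t-1},\qquad\widehat Q_t=\widehat X_t\cdot\widehat Q_{t-1},\qquad\widehat Q_0=Q'_0 .
\]
The first $p$ columns of $\widehat Q_t$ and $Q_t'$ agree. Let $\widehat\lambda_j$, for $j\le k$, be the limits of $T^{-1}\E\gamma_j(\widehat X_{T,0},Q'_0)$ along a common subsequence. Then $\widehat\lambda_j=\lambda'_j$ for $j\le p$.

In the product $\widehat X_{T,0}$, replace $\widehat X_t$ by $X_t$ for $t=T,T-1,\ldots,1$ in turn. Each replacement adds the conditionally independent Gaussian $\theta G''_t(1-\Pi_{t-1})$. By \eqref{eq:sub}, it does not decrease the expected log-volume of the image of $Q_0'^{[k]}$. Hence
\begin{equation}\label{eq:bellman}
\Lambda_k\ge\Lambda'_p+\sum_{j=p+1}^k\widehat\lambda_j .
\end{equation}

\Part{Part 2: A renewal inequality.}
Fix $j\in(p,k]$. Let $x_t$ be the $j$th column of $\widehat Q_t$, and let $P_t$ project onto the orthogonal complement of the preceding columns. Put $\xi_t=G''_tx_{t-1}$ and $\rho_t^2=\exp\gamma_j(\widehat X_t,\widehat Q_{t-1})$. Then
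\[
\rho_tx_t=P_tX'_tx_{t-1}+\theta P_t\xi_t .
\]
The update of $P_t$ uses $G_t''$ only through $G''_t(1-P_{t-1})$, and $x_{t-1}=P_{t-1}x_{t-1}$. So the $\xi_t$ are iid Gaussian vectors of covariance $1/n$, independent of the whole process $(X'_t,Q_t',P_t)_t$. Since $P_t$ has rank at least $\e n$, each fixed moment of $\rho_t^{\pm1}$ is bounded.

Let $\Omega_l=P_tX'_tP_{t-1}\cdots X'_{t-l+1}P_{t-l}$, with $\Omega_0=P_t$. For $t>L$, iteration gives
\[
x_t=\frac{\Omega_Lx_{t-L}}{\rho_t\cdots\rho_{t-L+1}}+\theta\sum_{l=0}^{L-1}\frac{\Omega_l\xi_{t-l}}{\rho_t\cdots\rho_{t-l}} .
\]
The inner products between distinct numerators have $L^2$ norm at most $C_Ln^{-1/2}$. The same bound holds for $\|\Omega_l\xi_{t-l}\|^2-n^{-1}\|\Omega_l\|_{\HS}^2$. As $\|x_t\|=1$, Cauchy--Schwarz yields
\[
\frac{\theta^2}n\sum_{l=0}^{L-1}\E\frac{\|\Omega_l\|^2_{\HS}}{(\rho_t\cdots\rho_{t-l})^2}\le1+C_Ln^{-1/2}.
\]
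Each $\Pi_s-P_s$ is a projection of rank less than $r$. Replacing every $P_s$ by $\Pi_s$ in $\Omega_l$ therefore changes the left side by at most $C_L\sqrt\beta$. After this replacement, $\Omega_l$ is, in the bases $Q'_{t-l}$ and $Q_t'$, the lower right corner of the triangular factor of $X'_{t,t-l}Q'_{t-l}$. Its squared norm is then at least $\sum_{i>p}\exp\gamma_i(X'_{t,t-l},Q'_{t-l})$. Apply Jensen's inequality to each term, for the expectation and for the average over $t\le T$. Letting $T\to\infty$ along the subsequence gives
\begin{equation}\label{eq:renewal}
\frac{\theta^2}n\sum_{l=0}^{L-1}\sum_{i>p}\exp\big(l\lambda'_i-(l+1)\widehat\lambda_j\big)\le1+C_L\big(\sqrt\beta+n^{-1/2}\big).
\end{equation}

\Part{Part 3: The logarithmic divergence.}
Suppose that $\widehat\lambda_j\le\lambda'_p+1/L$, and let $\beta\le1/(2L)$. For $2/\e\le l<L$, keep only the indices $i$ with $r\le i-k\le n/l$. There are at least $n/(2l)$ of them, and by \eqref{eq:regular} each contributes at least $e^{-\kappa-C}$ to the inner sum. The left side of \eqref{eq:renewal} is therefore at least $c\sum_{2/\e\le l<L}1/l$, with $c$ independent of $L$ and $\beta$. Choose $L$ so that this exceeds $3$, and then $\beta$ so that the right side is at most $2$. This is a contradiction. Thus $\widehat\lambda_j>\lambda'_j+1/L$ for each $j\in(p,k]$, and \eqref{eq:bellman} gives $\Lambda_k\ge\Lambda_k'+r/L$.
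\end{proof}

A determinant can respond to noise in this way only if the matrix has many small singular values. The next lemma makes this precise, uniformly in the boundary conditions.

\begin{lemma}\label{lem:block}
Suppose $k\le(1-\e)n$ and $\Lambda_k-\Lambda'_k\ge\delta n$. There are $L,\eta_0,c>0$, depending only on $\sigma,\e,\delta$, and a set of \emph{good} tuples $(A_1,\ldots,A_L)$ of probability at least $c$, with the following property. Fix a good tuple, $\eta\in(0,\eta_0]$, and $n\times k$ isometries $U,V$. Then $M=V^*X_{L,0}U$ satisfies
\[
\P\big(\tr(M^*M+\eta^2)^{-1}<cn/\eta\big)\le C_\eta/n .
\]
\end{lemma}

\begin{proof}
Write $\E_G$ for expectation given the $A_t$, and put
\[
\Delta=\E_G\log\|\wedge^kX_{L-1,1}\|^2-\E_G\log\|\wedge^kX'_{L,0}\|^2 .
\]
Lemma \ref{lem:basic} gives $\E\Delta\ge L\delta n-Cn$ and $\Delta\le CLn$, with $C$ independent of $L$. For large $L$, the event $\Delta\ge L\delta n/2$ thus has probability at least $c$. These are the good tuples.

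Fix one. For $z\in\C$ put $M_z=V^*(A_L+zG_L)\cdots(A_1+zG_1)U$ and
\[
F(z)=\E_G\log\det(M_z^*M_z+\eta^2).
\]
The determinant is a sum of squared moduli of polynomials in $z$. So $F$ is subharmonic and radial, and hence convex in $\log|z|$. By Lemma \ref{lem:basic}(b),
\[
F(\sigma)\ge\E_G\log\|\wedge^kX_{L-1,1}\|^2-Cn .
\]
Since $s_i(M_{\sigma/2})$ is bounded by the $i$th singular value of the full product,
\[
F(\sigma/2)\le\E_G\log\|\wedge^kX'_{L,0}\|^2+n\eta^2\,\E_Gs_k(X'_{L,0})^{-2}.
\]
The last expectation is at most $C^L$, by Lemma \ref{lem:basic}(a) applied to the successive images of a $k$-dimensional subspace. Choosing $L$ large and then $\eta_0$ small, we get $F(\sigma)-F(\sigma/2)\ge n$. Convexity gives $\sigma F'(\sigma)\ge n$.

We compute this derivative by the heat equation. For a direction $\dot M$,
\[
\partial_w\partial_{\bar w}\big|_{w=0}\log\det\big((M+w\dot M)^*(M+w\dot M)+\eta^2\big)=\eta^2\tr\big[(M^*M+\eta^2)^{-1}\dot M^*(MM^*+\eta^2)^{-1}\dot M\big].
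\]
Take $\dot M=V^*X_{L,t}E_{ab}X_{t-1,0}U$ and sum over $a,b,t$. With $v=\frac\eta n\tr(M^*M+\eta^2)^{-1}\le1/\eta$, this gives
\[
n\le\sigma F'(\sigma)\le2\sigma^2Ln\;\E_G\Big[v^2\prod_{t=1}^L\max(1,\|X_t\|^2)\Big].
\]
By Lemma \ref{lem:basic}(a), $\E_Gv^2\ge c$ once $n$ is large in terms of $\eta$, with $c$ independent of $\eta$. Resampling one column of one $G_t$ changes $M$ by rank one, and so changes $v$ by at most $1/(\eta n)$, by interlacing. The Efron--Stein inequality gives $\Var v\le L/(\eta^2n)$, and Chebyshev's inequality finishes the proof.
\end{proof}

For a matrix $M$, let $u_k(M)$ be the ratio of its leading principal minors of orders $k$ and $k-1$. The next lemma bounds this pivot. Spherical integrals like the one in its proof appear in \cite{MO,Fy}, and the distance estimate at the end is that of \cite{SST}.

\begin{lemma}\label{lem:pivot}
Let $B_0$ be $k\times k$ with $2\le k\le n$ and $\|B_0\|\le1$, and let $B$ consist of its first $k-1$ columns. If $q>0$ satisfies $\frac{\sigma^2}n\tr(BB^*+q)^{-1}\ge1$, then
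\[
\E\big|\log|u_k(B_0+\sigma G)|^2\big|\le C+C\log(1+1/q).
\]
The value $q=\sigma^2/n$ is always admissible.
\end{lemma}

\begin{proof}
The last statement holds because $BB^*$ is singular. Put $s=\sigma^2/n$. Let $M$ be the first $k-1$ columns of $B_0+\sigma G$, and let $x\in\C^k$ be a unit vector with $M^*x=0$ and uniformly random phase. We first show that
\begin{equation}\label{eq:deloc}
\E|\langle x,b\rangle|^2\le2s/q\qquad\text{for every fixed $b$ with }\|b\|\le1 .
\end{equation}

For a fixed unit vector $x$, the vector $M^*x$ is independent of the restriction of $M^*$ to $x^\perp$. By the Kac--Rice formula on projective space, the normal vector therefore has density proportional to
\[
e^{-\|B^*x\|^2/s}\;\E\big|\det(M^*|_{x^\perp})\big|^2=e^{-\|B^*x\|^2/s}\;x^*\,\E[\adj(MM^*)]\,x .
\]
Work in singular bases for $B$, and let $\mu_i\ge0$ be the eigenvalues of $BB^*$. The law of $MM^*$ is invariant under conjugation by diagonal unitaries, so $\E\adj(MM^*)$ is diagonal. Thus the phases of the $x_i$ are independent and uniform, and it suffices to bound each $\E w_i$, where $w_i=|x_i|^2$.

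The law of $w$ on the simplex is a mixture over $j$ of laws with density proportional to $w_je^{-\sum\mu_iw_i/s}$. The $j$th of these arises from a law of the form $e^{-\sum\mu_iw_i/s}$ in one more variable, by listing $\mu_j$ twice and adding the two corresponding coordinates. So \eqref{eq:deloc} follows if we show that $\E w_i\le s/q$ under any density proportional to $e^{-\sum\mu_lw_l/s}$ with $s\sum_l(\mu_l+q)^{-1}\ge1$.

Under such a law, the $w_l$ are independent exponential variables conditioned to sum to one. Efron's theorem \cite{Ef} states that, for independent variables with log-concave densities, the conditional mean of each given their sum is nondecreasing in the sum. Hence $\E[w_l\mid w_i]$ is nonincreasing in $w_i$, and $\E w_iw_l\le\E w_i\,\E w_l$ for $l\ne i$. Integrating by parts along the segments where only $w_i$ and $w_l$ vary gives
\[
\E w_i-\E w_l=\frac{\mu_l-\mu_i}s\,\E w_iw_l\le\frac{\mu_l}s\,\E w_i\,\E w_l .
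\]
So $\E w_l\ge s/(\mu_l+s/\E w_i)$, which is trivially true for $l=i$ as well. Summing over $l$ gives $s\sum_l(\mu_l+s/\E w_i)^{-1}\le1$, whence $s/\E w_i\ge q$. This proves \eqref{eq:deloc}.

Return to the original bases, and let $b+\sigma\xi$ be the last column of $B_0+\sigma G$. Cofactor expansion gives $|u_k|^2=\omega_1/\omega_2$, where
\[
\omega_1=|\langle x,b+\sigma\xi\rangle|^2/s,\qquad\omega_2=|x_k|^2/s .
\]
By \eqref{eq:deloc}, both have mean at most $1+2/q$. It remains to bound $\E\log^+(1/\omega_i)$. A complex Gaussian $\zeta$ of variance $s$ and any mean satisfies $\P(|\zeta|^2\le st)\le t$. This handles $\omega_1$.

For $\omega_2$, write $M$ as a square matrix $M_1$ above a row $\rho^*$. Then
\[
|x_k|^{-2}=1+\|(M_1^*)^{-1}\rho\|^2=1+\|\rho\|^2/D^2,
\]
where $D$ is the distance from $M_1\rho/\|\rho\|$ to $M_1(\rho^\perp)$. Given $\rho$ and the restriction of $M_1$ to $\rho^\perp$, this distance is the modulus of a complex Gaussian of variance $s$. Since $\E\|\rho\|^2\le1+\sigma^2$, we get $\E\log^+(1/\omega_2)\le C$.
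\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forget}]
By Lemma \ref{lem:basic}(c), the sequence $\Lambda_k-\Lambda'_k$ has bounded increments for $k\le(1-\e)n$. In view of Lemma \ref{lem:increase}, and after renaming $\e$ and $\delta$, it suffices to prove \eqref{eq:forget} when $\e n\le k\le(1-\e)n$ and $\Lambda_k-\Lambda_k'\ge\delta n$.

Divide time into blocks of length $L$, and let the $\tau$th block be the first good one in the sense of Lemma \ref{lem:block}. The blocks are independent, so $\E\tau\le C$. Condition on all of the $A_s$, and put $t=\tau L+1$. We will bound the conditional expectation in \eqref{eq:forget} by $Ct$. For $T<t$ this follows from Lemma \ref{lem:basic}(a), so assume $T\ge t$.

Let $H$ be an independent Haar unitary matrix, and put $Q_s=X_{s,0}\cdot Q$ and $H_t=X_{T,t}^*\cdot H$. Multiplying by a triangular matrix, upper on the right or lower on the left, multiplies $u_k$ by its $k$th diagonal entry. We may therefore evaluate $\log|u_k(H^*X_{T,0}Q)|^2$ in two ways:
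\begin{equation}\label{eq:twoways}
\begin{split}
\gamma_k(X_{T,0},Q)&+\log|u_k(H^*Q_T)|^2\\
&=\gamma_k(X_{T,t}^*,H)+\log|u_k(H_t^*X_tQ_{t-1})|^2+\gamma_k(X_{t-1,0},Q).
\end{split}
\end{equation}
The first term on the right does not depend on $Q$. The last has $L^1$ norm at most $Ct$. The matrix $H^*Q_T$ is Haar, so it has the law of the unitary factor of $\sigma G$. Lemma \ref{lem:pivot} with $B_0=0$ and $q=\sigma^2k/n$, together with Lemma \ref{lem:basic}(a), shows that $\log|u_k(H^*Q_T)|^2$ is bounded in $L^1$.

For the remaining term, note that $H_t$ and $Q_{t-1}$ are independent of $G_t$. We can thus apply Lemma \ref{lem:pivot} with $B_0=(H_t^{[k]})^*A_tQ_{t-1}^{[k]}$. Write $(H_t^{[k]})^*A_t=NV^*$ with $V$ an isometry and $\|N\|\le1$, and put $U=Q_{t-L-1}^{[k]}$. Both $U$ and $V$ are independent of the noise in the good block. We have
\[
B_0=NMR^{-1},\qquad M=V^*X_{t-1,t-L-1}U,
\]
where $R$ is the $k\times k$ triangular factor of $X_{t-1,t-L-1}U$. By Lemma \ref{lem:basic}(a), $\|R^{-1}\|\le C_1$ with probability $1-O(1/n)$, for a constant $C_1$. On this event $s_i(B_0)\le C_1s_i(M)$ for all $i$. Lemma \ref{lem:block} now shows that, with probability $1-O_\eta(1/n)$,
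\[
\tr(BB^*+C_1^2\eta^2)^{-1}\ge\tr(B_0B_0^*+C_1^2\eta^2)^{-1}\ge\frac{cn}{C_1^2\eta}.
\]
Fix $\eta$ so small that the right side is at least $n/\sigma^2$. On this event we use $q=C_1^2\eta^2$ in Lemma \ref{lem:pivot}, and on its complement we use $q=\sigma^2/n$. The remaining term has $L^1$ norm at most $C+C(\log n)/n$. Subtracting the identities \eqref{eq:twoways} for $Q$ and $Q'$ completes the proof.
\end{proof}

\subsection{Equal spacing}
We first turn \eqref{eq:forget} into a second moment bound, by an argument of John--Nirenberg type \cite{Ga}. It is important that the constant does not depend on $j-i$.

\begin{lemma}\label{lem:second}
Let $i<j\le(1-\e)n$ both satisfy \eqref{eq:forget}. Suppose $T\le n$ and $T(\lambda_i-\lambda_j)\le\kappa$. Then for every $Q$,
\[
\E\big[(\gamma_i-\gamma_j)(X_{T,0},Q)^2\big]\le C_{K,\kappa}.
\]
\end{lemma}

\begin{proof}
Put $Z_t=(\gamma_i-\gamma_j)(X_{t,0},Q)$ for $t\le T$. Comparison with a $\nu$-distributed initial flag gives $\E Z_t\le\kappa+2K$. Comparison with a Haar initial flag and Lemma \ref{lem:iso}(a) give $\E\max(-Z_t,0)\le1+2K$. So $\E|Z_t|\le K_1:=\kappa+6K+2$, uniformly in $Q$. By the Markov property,
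\[
\E\big[\,|Z_T-Z_t|\ \big|\ X_1,\ldots,X_t\big]\le K_1 .
\]
Let $Z^*=\max_t|Z_t|$ and $D=\max_t|Z_t-Z_{t-1}|$. Lemma \ref{lem:basic}(a) and $T\le n$ give $\E D^2\le C$. Stopping when $|Z_t|$ first exceeds $x$, we obtain
\[
\E(|Z_T|-x)^+\le\E\big[(D+K_1)\mathbf 1_{Z^*>x}\big].
\]
Integrating over $x>0$ gives $\frac12\E Z_T^2\le\|D+K_1\|_2\|Z^*\|_2$. Finally $|Z_t|\le\E[|Z_T|\mid X_1,\ldots,X_t]+K_1$, so Doob's inequality gives $\|Z^*\|_2\le2\|Z_T\|_2+K_1$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Fix $\e>0$ and take $K$ from Theorem \ref{thm:forget}. Fix a large integer $m$, and put $T=\lfloor n/m\rfloor$ and $W_a=\{a+1,\ldots,a+6m\}$. Call $a\le(1-\e)n-6m$ \emph{typical} if
\begin{enumerate}[(1)]
\item every $k\in W_a$ satisfies \eqref{eq:forget};
\item $\lambda_{a+1}-\lambda_{a+6m}\le\kappa m/n$;
\item $\|\nu-\nu^{W_a}\|_1\le m^{-2}$.
\end{enumerate}
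By Lemma \ref{lem:basic}(c) we can choose $\kappa$, independently of $m$, so that (2) fails for at most $\e n$ values of $a$. With Theorems \ref{thm:haar} and \ref{thm:forget}, this shows that all but $4\e n$ indices are typical for large $n$.

Let $a$ be typical. Take $Q\sim\nu$, and let $Y$ be the $W_a\times W_a$ block of the triangular factor of $X_{T,0}Q$. For $1\le j\le6m$, the function $Q\mapsto\E\gamma_{a+j}(X_{T,0},Q)$ has oscillation at most $K$, by (1). Its $\nu$-integral is $T\lambda_{a+j}$, and by \eqref{eq:window} its $\nu^{W_a}$-integral is $\E\ell_j(Y)$. Hence
\begin{equation}\label{eq:compare}
|T\lambda_{a+j}-\E\ell_j(Y)|\le Km^{-2}.
\end{equation}
Again by \eqref{eq:window}, $S(Y)$ is the average of $(\gamma_{a+m}-\gamma_{a+5m})(X_{T,0},QU)$ over $U\in U(W_a)$. Lemma \ref{lem:second} and (2) give $\E S(Y)^2\le C$, with $C$ independent of $m$. For any $x>0$, Lemma \ref{lem:iso}(b) now yields
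\[
\E V(Y)\le Ce^{Cx}m^{-1/2}+\frac{2\,\E S(Y)^2}x .
\]
Taking $x$ to be a small multiple of $\log m$ gives $\E V(Y)\le C/\log m$. Combining this with \eqref{eq:compare}, we find
\[
\frac1{2m}\sum_{j=2m}^{4m-1}n\,|g_{a+j+1}-g_{a+j}|\le\frac{n}{2mT}\Big(\E V(Y)+\frac{8K}m\Big)\le\frac C{\log m}.
\]
Average over $a$, bounding each truncated term by $1$ when $a$ is not typical. This gives
\[
\limsup_{n\to\infty}\frac1n\sum_{k=1}^{n-2}\min\big(1,\,n|g_{k+1}-g_k|\big)\le4\e+\frac C{\log m},
\]
where $C$ depends only on $\sigma$ and $\e$. Let $m\to\infty$, and then $\e\to0$.
\end{proof}

\begin{thebibliography}{AFGQ}

\bibitem[Ah]{Ah} A. Ahn, \emph{Extremal singular values of random matrix products and Brownian motion on $\GL(N,\C)$}, arXiv:2201.11809.

\bibitem[AVP]{AVP} A. Ahn and R. Van Peski, \emph{Lyapunov exponents for truncated unitary and Ginibre matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{59} (2023).

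\bibitem[ABK]{ABK} G. Akemann, Z. Burda and M. Kieburg, \emph{From integrable to chaotic systems: universal local statistics of Lyapunov exponents}, EPL \textbf{126} (2019), 40001.

\bibitem[AFGQ]{AFGQ} J. Atnip, G. Froyland, C. Gonz\'alez-Tokman and A. Quas, \emph{Universal gap growth for Lyapunov exponents of perturbed matrix products}, arXiv:2312.03181.

\bibitem[BDQ]{BDQ} S. Bednarski, J. DeWitt and A. Quas, \emph{Effective gaps between singular values of non-stationary matrix products subject to non-degenerate noise}, arXiv:2507.04058.

\bibitem[BQ]{BQ} S. Bednarski and A. Quas, \emph{Lyapunov exponents of orthogonal-plus-normal cocycles}, arXiv:2309.08193.

\bibitem[BBP]{BBP} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, arXiv:2007.15827.

\bibitem[Dr]{Dr} R. Drogin, \emph{Quantitative Furstenberg theory for large random matrices}, arXiv:2608.22543.

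\bibitem[Ef]{Ef} B. Efron, \emph{Increasing properties of P\'olya frequency functions}, Ann. Math. Statist. \textbf{36} (1965), 272--279.

\bibitem[Fo]{Fo} P. J. Forrester, \emph{Lyapunov exponents for products of complex Gaussian random matrices}, J. Stat. Phys. \textbf{151} (2013), 796--808.

\bibitem[FGQ]{FGQ} G. Froyland, C. Gonz\'alez-Tokman and A. Quas, \emph{Stochastic stability of Lyapunov exponents and Oseledets splittings for semi-invertible matrix cocycles}, arXiv:1310.2398.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963), 377--428.

\bibitem[FK]{FK} H. Furstenberg and H. Kesten, \emph{Products of random matrices}, Ann. Math. Statist. \textbf{31} (1960), 457--469.

\bibitem[Fy]{Fy} Y. V. Fyodorov, \emph{Kac--Rice inspired approach to non-Hermitian random matrices}, arXiv:2506.21058.

\bibitem[Ga]{Ga} A. M. Garsia, \emph{Martingale Inequalities: Seminar Notes on Recent Progress}, Benjamin, 1973.

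\bibitem[GN]{GN} I. M. Gelfand and M. A. Naimark, \emph{Unitary representations of the classical groups}, Trudy Mat. Inst. Steklov \textbf{36} (1950).

\bibitem[HJ]{HJ} B. Hanin and T. Jiang, \emph{Global universality of singular values in products of many large random matrices}, arXiv:2503.07872.

\bibitem[IN]{IN} M. Isopi and C. M. Newman, \emph{The triangle law for Lyapunov exponents of large random matrices}, Comm. Math. Phys. \textbf{143} (1992), 591--598.

\bibitem[Jo]{Jo} K. Johansson, \emph{Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices}, Comm. Math. Phys. \textbf{215} (2001), 683--705.

\bibitem[LSY]{LSY} B. Landon, P. Sosoe and H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019), 1137--1332.

\bibitem[Le]{Le} P. Lessa, \emph{Entropy and dimension of disintegrations of stationary measures}, arXiv:1908.01754.

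\bibitem[LWW]{LWW} D.-Z. Liu, D. Wang and Y. Wang, \emph{Lyapunov exponent, universality and phase transition for products of random matrices}, arXiv:1810.00433.

\bibitem[MO]{MO} A. Maltsev and M. Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, arXiv:2310.11429.

\bibitem[MW]{MW} N. D. Mermin and H. Wagner, \emph{Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models}, Phys. Rev. Lett. \textbf{17} (1966), 1133--1136.

\bibitem[Ne]{Ne} C. M. Newman, \emph{The distribution of Lyapunov exponents: exact results for random matrices}, Comm. Math. Phys. \textbf{103} (1986), 121--126.

\bibitem[Os]{Os} V. I. Oseledets, \emph{A multiplicative ergodic theorem. Characteristic Ljapunov exponents of dynamical systems}, Trudy Moskov. Mat. Obshch. \textbf{19} (1968), 179--210.

\bibitem[SST]{SST} A. Sankar, D. A. Spielman and S.-H. Teng, \emph{Smoothed analysis of the condition numbers and growth factors of matrices}, SIAM J. Matrix Anal. Appl. \textbf{28} (2006), 446--476.

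\end{thebibliography}

\end{document}
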